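# The Lyapunov centre theorem for wave and Schrödinger equations on arbitrary planar domains and surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small time-periodic solutions of nonlinear wave and Schrödinger equations on arbitrary planar domains of finite area and on arbitrary compact surfaces, for sets of frequencies of density one. We also construct two-frequency quasi-periodic solutions of the cubic Schrödinger equation there. The only spectral information used to control the small divisors is the Weyl upper bound. We need no Diophantine condition, no separation of eigenvalues, no localisation of eigenfunctions and no regularity of the boundary.

## 1. Introduction

Lyapunov's centre theorem says that a linear oscillation of a Hamiltonian system continues to a family of nonlinear periodic orbits if no other linear frequency is an integer multiple of its own. For a PDE the problem has small divisors, and one expects a Cantor family.

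### 1.1 Previous results

In one space dimension the theory goes back to Kuksin [Ku], Wayne [Wa] and Craig–Wayne [CW]. Completely resonant strings were treated in [GMP, BB1].

In higher dimension, periodic and quasi-periodic solutions are known in the following geometries.

* **Standard tori and cubes.** See Bourgain [Bo1, Bo2, Bo3], Eliasson–Kuksin [EK], Berti–Bolle [BB2, BB3] and Procesi–Procesi [PP]. Gentile and Procesi [GP], whose paper is our starting point, proved a general theorem on periodic solutions. Its main hypotheses are a Diophantine condition, a nondegenerate solution of the (possibly infinite-dimensional) bifurcation equation, and separation of the small divisors into clusters.
* **Zoll manifolds.** See Berti–Bolle–Procesi [BBP].
* **Compact Lie groups and homogeneous spaces.** See Berti–Procesi [BP] and Berti–Corsi–Procesi [BCP].
* **Flat tori**, for forced equations. See Berti–Maspero [BM].

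All these proofs rely on the fine structure of the spectrum, which is unavailable on a general domain.

I know of two related results in general geometry. Baldi [Ba] constructed periodic solutions of the forced Kirchhoff equation on smooth domains, using the special nonlocal form of its nonlinearity. Bambusi, Bernier, Grébert and Imekraz [BBGI] proved almost global existence on arbitrary closed manifolds, which is a finite-time statement. To my knowledge, the small divisor problem for periodic solutions with a local nonlinearity such as $u^3$ has not been solved on a general domain or manifold of any dimension greater than one. We solve it in dimension two.

### 1.2 Results

Let $X$ be a finite measure space. Let $A$ be a self-adjoint operator on $L^2(X;\mathbb R)$, bounded below and with compact resolvent. Denote its eigenvalues by $\Lambda_1\le\Lambda_2\le\cdots$ and its orthonormal eigenfunctions by $\varphi_j$. We assume throughout:

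**(A1)** $\#\{j:\Lambda_j\le\Lambda\}\le C\Lambda$ for $\Lambda\ge1$.

**(A2)** $\|\psi\|_{L^\infty}\le C\|(A+c)^\zeta\psi\|_{L^2}$ for some $c>-\Lambda_1$ and $0<\zeta<1$.

Both follow from the bound $\sum_{\Lambda_j\le\Lambda}\varphi_j(x)^2\le C\Lambda$ for $\Lambda\ge1$: integrate for (A1), and use Cauchy–Schwarz with $\zeta>1/2$ for (A2). That bound follows in turn from the heat kernel estimate $e^{-tA}(x,x)\le C/t$, $0<t\le1$. Hence (see [Da]) the hypotheses hold for:

* the Dirichlet Laplacian on **any open subset of $\mathbb R^2$ of finite area**;
* the Laplace–Beltrami operator on **any closed surface**;
* the Neumann Laplacian on any bounded Lipschitz planar domain;
* any of these plus a bounded potential.

They also hold for the hinged plate operator, the square of the Dirichlet Laplacian, on any bounded open set in dimension $d\le4$. There $\sum_{\Lambda_j\le\Lambda}\varphi_j(x)^2\le C\Lambda^{d/4}$.

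A measurable set $\mathcal E\subset(0,1)$ *has density one* if $|\mathcal E\cap(0,\eta)|/\eta\to1$ as $\eta\to0$.

**Theorem 1 (Lyapunov centre theorem).** *Let $f(x,u)=\sum_{k\ge\ell}f_k(x)u^k$, with $f_k$ real, $\|f_k\|_\infty\le C^k$, and $\ell\ge3$ odd. Let $\lambda^2>0$ be a simple eigenvalue of $A$ with normalised eigenfunction $\varphi$. Assume that*
$$n^2\lambda^2\notin\operatorname{spec}A\quad(n=0,2,3,\dots),\qquad \beta:=\int_Xf_\ell\,\varphi^{\ell+1}\ne0. \tag{1}$$
*Then, for all $\eta$ in a set of density one, the equation*
$$u_{tt}+Au+f(x,u)=0$$
*has a real solution $u\in C^\infty(\mathbb R;D(A))$ of minimal period $2\pi/\omega$, where $\omega^2=\lambda^2+\eta\operatorname{sign}\beta$. For a constant $\alpha_0>0$ it satisfies, uniformly in $(t,x)$,*
$$u=\eta^{1/(\ell-1)}\big(\alpha_0\,\varphi(x)\cos\omega t+o(1)\big)\qquad(\eta\to0).$$

The first condition in (1) is Lyapunov's own, with no quantitative strengthening. The second says that the frequency varies with the amplitude.

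**Theorem 2 (membranes of any shape).** *Let $\Omega\subset\mathbb R^2$ be a connected open set of finite area, with first Dirichlet eigenvalue $\Lambda_1$. There is a set $Z\subset\mathbb R$, finite in every bounded interval, with the following property. If $m>-\Lambda_1$ and $m\notin Z$, then for all $\eta$ in a set of density one the Dirichlet problem for*
$$u_{tt}-\Delta u+mu\pm u^3=0$$
*has a solution of size $O(\sqrt\eta)$ and minimal period $2\pi/\omega$, where $\omega^2=\Lambda_1+m\pm\eta$.*

*The same conclusion holds for $\Omega=(0,\pi)^2$ and $m=0$, where there are infinitely many exact resonances.*

**Theorem 3 (two-dimensional tori for NLS).** *Let $\Lambda_a<\Lambda_b$ be simple eigenvalues of $A$, and suppose that no other eigenvalue lies in $\Lambda_a+(\Lambda_b-\Lambda_a)\mathbb Z$. Suppose that*
$$\mathsf T=\begin{pmatrix}\int\varphi_a^4&2\int\varphi_a^2\varphi_b^2\\ 2\int\varphi_a^2\varphi_b^2&\int\varphi_b^4\end{pmatrix}$$
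*is invertible. Fix $\alpha_1,\alpha_2>0$, excluding at most two values of $\alpha_1/\alpha_2$. Then, for all $\eta$ in a set of density one, the equation $iu_t+Au\pm|u|^2u=0$ has a quasi-periodic solution*
$$u=\sqrt\eta\,\big(\alpha_1\varphi_ae^{i\omega_1t}+\alpha_2\varphi_be^{i\omega_2t}+o(1)\big)$$
*with rationally independent frequencies $(\omega_1,\omega_2)=(\Lambda_a,\Lambda_b)\pm\eta\,\mathsf T(\alpha_1^2,\alpha_2^2)$.*

All three follow from Theorem 4 below. In the terms of [GP], it says that in dimension two the nondegeneracy hypothesis alone suffices, on any domain.

We do not treat the Laplacian on general domains of dimension three or more, tori with more frequencies, or linear stability. Our solutions are $C^\infty$ in time, whereas those of [GP] are Gevrey.

### 1.3 The method

A Newton scheme needs off-diagonal decay, in the time-Fourier index $n$, of the inverse of the linearised operator truncated to $|n|\le M$. Let $\varepsilon$ be the size of the frequency shift. Weyl's bound allows a proportion of order $\varepsilon$ of *all* harmonics $n$ to be nearly resonant, in an arbitrary pattern. So there are no separated clusters to work with. Two ideas replace them.

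The first is to bound the exponentially weighted inverse by Jensen's inequality in the spectral parameter. The small eigenvalues $\mu_i$ then enter only through a sum $\sum\log_+(R/|\mu_i|)$. The location of their eigenvectors is irrelevant, and the average of this sum over the frequency is controlled by (A1).

This first-moment bound fails with a probability that is small but does not decrease with $M$, so we cannot discard the frequencies where it fails. The second idea is to keep them. At such a frequency one step of the scheme loses accuracy by a bounded factor in the exponent, while at the other frequencies it gains. The logarithm of the accuracy exponent thus performs a random walk with positive drift. We discard a frequency when its walk falls too far behind.

The ingredients are classical: exponential conjugation (Combes–Thomas [CT]) and eigenvalue variation (Wegner [We]; see [BB2, BB3] for its use in Nash–Moser schemes). Subharmonicity is also used, in a different way, in Bourgain's Green's function estimates [Bo3].

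## 2. The general theorem

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $D=-i\partial_t$. Write $U=\sum_nU_n(x)e^{int}$ and $\|U\|^2=\sum_n\|U_n\|_{L^2}^2$. Consider
$$AU-p(D)U-\eta\,q(D)U+f(U)=0,\qquad f(U)=\sum_{j+k\ge\ell}f_{jk}(x)U^j\bar U^k, \tag{2}$$
where $\ell\ge2$, the $f_{jk}$ are real, and $\|f_{jk}\|_\infty\le C^{j+k}$. Let $f^0$ be the part of $f$ of degree $\ell$. We work in a real Hilbert space $\mathcal H\subset L^2(\mathbb T\times X)$, in one of two cases.

**(W)** Here $p(n)=\lambda^2n^2$ with $\lambda>0$, $q(n)=\pm n^2$, and $f$ does not depend on $\bar U$. The space $\mathcal H$ consists of the real functions that are even in $t$. If $f$ is odd, we may also restrict $\mathcal H$ to odd harmonics $n$.

**(S)** Here $p(n)=p_0+p_1n$ and $q(n)=q_0+q_1n$ are real, with $p_1>0$ and $q_1\ne0$, and $\partial f/\partial U$ is real-valued. The space is $\mathcal H=\{U:U(-t)=\overline{U(t)}\}$.

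In both cases the coefficients $U_n$ are real, $f$ maps small bounded elements of $\mathcal H$ to $\mathcal H$, and its differential is a symmetric operator on $\mathcal H$. Let $\kappa\in\{1,2\}$ be the common degree of $p$ and $q$, and let $\sigma$ be the sign of the leading coefficient of $q$.

Let $\Pi$ be the orthogonal projection onto
$$\mathcal N=\{U\in\mathcal H: AU_n=p(n)U_n\text{ for all }n\}.$$
This space may be infinite-dimensional. The *bifurcation equation* is
$$q(D)v=\Pi f^0(v),\qquad v\in\mathcal N. \tag{3}$$
A bounded solution $v$ is *nondegenerate* if $\psi=0$ is the only $\psi\in\mathcal N$ satisfying $q(D)\psi=\Pi\,df^0(v)\psi$ coefficient by coefficient.

**Theorem 4.** *Let $v\in C^\infty(\mathbb T;L^\infty(X))$ be a nondegenerate solution of (3). For all $\eta$ in a set of density one, (2) has a solution $U_\eta\in\mathcal H\cap C^\infty(\mathbb T;D(A))$, and $\eta^{-1/(\ell-1)}U_\eta\to v$ uniformly as $\eta\to0$.*

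### Rescaling and norms

Put $\eta=\varepsilon s$ with $s\in[1,2]$, and $U=\varepsilon^{1/(\ell-1)}u$. Equation (2) becomes
$$F(s,u):=L^0(s)u+g(u)=0,$$
where
$$L^0(s)=\varepsilon^{-1}\big(A-p(D)\big)-s\,q(D),\qquad g(u)=\varepsilon^{-\ell/(\ell-1)}f(\varepsilon^{1/(\ell-1)}u).$$
The function $v_s=s^{1/(\ell-1)}v$ satisfies $s\,q(D)v_s=\Pi f^0(v_s)$ and $df^0(v_s)=s\,df^0(v)$.

For $\rho\ge0$ set
$$|u|_\rho=\sum_ne^{\rho|n|}\|u_n\|_{L^\infty},\qquad \|u\|_\rho^2=\sum_ne^{2\rho|n|}\|u_n\|_{L^2}^2 .$$
Then $|uw|_\rho\le|u|_\rho|w|_\rho$, $\|uw\|_\rho\le|u|_\rho\|w\|_\rho$ and $\|u\|_\rho\le C|u|_\rho$.

On any fixed ball for $|\cdot|_\rho$ and for small $\varepsilon$, the map $g$ is a convergent power series. Each of its derivatives is bounded there uniformly in $\rho$ and $\varepsilon$, and $g\to f^0$ in $C^1$ as $\varepsilon\to0$.

Let $P_N$ be the projection onto the harmonics $|n|\le N$. Let $\mathcal D_N$ be the space of $u\in P_N\mathcal H$ with coefficients in $D(A)$, equipped with the graph norm. By (A2), $|\cdot|_\rho$ is continuous on $\mathcal D_N$. For functions of $s$ on an interval, put
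$$[\![w]\!]=\sup_s\big(|w|_0+|\partial_tw|_0+|\partial_sw|_0\big).$$

**Conventions.** In Sections 4–6, $N_0$ is a sufficiently large integer and $0<\varepsilon\le1/N_0$. Positive constants $c,C$ depend only on $A,p,q,f,v$. We fix $\theta=1/600$.

**Definition.** Let $N\ge N_0$ be an integer. An *$(N,b)$-family* is a $C^2$ map $u:I\to\mathcal D_N$, on a closed interval $I\subset[1,2]$ of length $N^{-8}$, such that
$$|F(s,u(s))|_0\le N^{-b},\qquad|\partial_s^2u(s)|_0\le N^{30},\qquad[\![u-v_s]\!]\le\frac2{N_0}-\frac1N. \tag{4}$$

## 3. Two lemmas on self-adjoint operators

For a self-adjoint operator $T$ with compact resolvent and eigenvalues $\mu_i$, counted with multiplicity, define
$$\nu_r(T)=\#\{i:|\mu_i|<r\},\qquad W_R(T)=\sum_i\log_+\frac R{|\mu_i|}=\int_0^R\nu_r(T)\,\frac{dr}r .$$

**Lemma 5.** *Suppose $T$ is invertible. Let $E$ be a bounded invertible operator mapping $D(T)$ onto itself, with $\|E\|\|E^{-1}\|\le e^H$ and $\|ETE^{-1}-T\|\le d$. Then, for $R\ge2d>0$,*
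$$\log\|ET^{-1}E^{-1}\|\le\log\frac4R+\frac{2d}R\,H+W_R(T).$$

*Proof.* Complexify the space. By continuity in $R$ we may assume that $\pm R$ are not eigenvalues. Put
$$G(z)=E(T-z)^{-1}E^{-1},\qquad B(z)=\prod_{|\mu_i|<R}\frac{R(z-\mu_i)}{R^2-\mu_iz}.$$
Then $BG$ is holomorphic near $|z|\le R$. Also $|B|=1$ on $|z|=R$, and $|B(0)|=e^{-W_R(T)}$.

We always have $\|G(z)\|\le e^H/|\operatorname{Im}z|$. If $|\operatorname{Im}z|\ge2d$, a Neumann series for $G(z)=(ETE^{-1}-z)^{-1}$ gives $\|G(z)\|\le2/|\operatorname{Im}z|$.

The part of the circle $|z|=R$ where $|\operatorname{Im}z|<2d$ has relative length $\frac2\pi\arcsin\frac{2d}R\le\frac{2d}R$. The mean of $\log(2/|\operatorname{Im}z|)$ over the circle is $\log(4/R)$. So the mean of $\log\|BG\|$ is at most $\log(4/R)+2dH/R$. Now apply Jensen's inequality at $z=0$ to $B(z)\langle G(z)x,y\rangle$ for unit vectors $x,y$. ∎

**Lemma 6.** *Let $T(s)$, for $s$ in a compact interval $I$, be self-adjoint, bounded below and with compact resolvent. Assume $T(s)-T(s_0)$ is bounded and $C^1$ in norm. Let $\mu_1(s)\le\mu_2(s)\le\cdots$ be the eigenvalues. Suppose that at most $K$ of the functions $\mu_i$ take a value in $[-\gamma,\gamma]$. Suppose also that*
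$$-\sigma\langle T'(s)\psi,\psi\rangle\ge w>0$$
*for every unit eigenvector $\psi$ of $T(s)$ with eigenvalue in $[-\gamma,\gamma]$. Then*
$$\int_I\nu_r(T(s))\,ds\le\frac{2rK}w\qquad(0<r\le\gamma).$$

*Proof.* By min–max, each $\mu=\mu_i$ is Lipschitz. Let $s$ be a point of differentiability. Take $s_k\to s$ and unit eigenvectors $\psi_k$ for $\mu(s_k)$. Since the resolvent is compact, a subsequence converges to a unit eigenvector $\psi$ for $\mu(s)$. The identity
$$(\mu(s_k)-\mu(s))\langle\psi_k,\psi\rangle=\langle(T(s_k)-T(s))\psi_k,\psi\rangle$$
gives $\mu'(s)=\langle T'(s)\psi,\psi\rangle$.

Hence the Lipschitz function $\tilde\mu=\max(-r,\min(\mu,r))$ satisfies $-\sigma\tilde\mu'\ge w\mathbf 1_{|\mu|<r}$ almost everywhere. Integrating gives $|\{s:|\mu(s)|<r\}|\le2r/w$. Sum over $i$. ∎

## 4. The linearised operator

In this section and the next, $u:I\to\mathcal D_N$ is an $(N,b)$-family with $10^4\le b\le N$. Set
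$$M=N^9,\qquad\delta=N^{-b},\qquad V(s)=dg(u(s)),\qquad L(s)=L^0(s)+V(s).$$
Note that $M|I|=N$. Let $L_M(s)$ be the compression of $L(s)$ to the harmonics $|n|\le M$. Let $L_{\rm out}(s)$ be its compression to $\theta M<|n|\le M$. Both are self-adjoint and bounded below, with compact resolvent.

We have $Vh=ah+\tilde a\bar h$, where $a=\partial_ug(u)$ and $\tilde a=\partial_{\bar u}g(u)$. Since $u$ has degree at most $N$, (4) gives $|u|_{1/N}+|\partial_tu|_{1/N}\le C$. Therefore
$$|g(u)|_{1/N}+|a|_{1/N}+|\tilde a|_{1/N}+|\partial_ta|_{1/N}+|\partial_t\tilde a|_{1/N}\le C,\qquad\|V\|+\|V'\|\le C. \tag{5}$$

In Fourier coefficients, $(Vh)_n=\sum_m(a_{n-m}+\tilde a_{n+m})h_m$. Moreover $\big||n|-|m|\big|\le|n\pm m|$. So for $E=e^{\rho|D|}$ with $0\le\rho\le1/N$,
$$\|EVE^{-1}-V\|\le\sum_k(e^{\rho|k|}-1)\big(\|a_k\|_\infty+\|\tilde a_k\|_\infty\big)\le C_1\rho, \tag{6}$$
with a constant $C_1\ge1$.

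### 4.1 Small eigenvalues move monotonically

**Lemma 7.** *There is $\gamma\in(0,1)$, independent of $N_0$, of $\varepsilon$ and of the family, such that the following holds for large $N_0$. Let $\psi$ be a unit eigenvector with eigenvalue in $[-\gamma,\gamma]$.*

*(i) If it is an eigenvector of $L_{\rm out}(s)$, then $-\sigma\langle L'(s)\psi,\psi\rangle\ge cM^\kappa$.*

*(ii) If it is an eigenvector of $L_M(s)$, then $-\sigma\langle L'(s)\psi,\psi\rangle\ge1$.*

*Proof.* We first show that, for either operator and any eigenvalue in $[-1,1]$,
$$-\sigma\langle L'(s)\psi,\psi\rangle\ge c\sum_n|n|^\kappa\|\psi_n\|^2-C. \tag{7}$$
Since $L'=-q(D)+V'$, this is immediate in case (W).

In case (S) it suffices to show that $\sum_{n<0}|n|\|\psi_n\|^2\le C$. There is a constant $n_*$ such that, for $n\le-n_*$ and small $\varepsilon$,
$$\varepsilon^{-1}(A-p(n))-s\,q(n)\ge|n|.$$
The eigenvalue equation and (5) give $\|L^0\psi\|\le C$. Hence $\sum_{n<0}|n|\|\psi_n\|^2\le n_*+\|L^0\psi\|\le C$. This proves (7), and (i) follows.

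Suppose (ii) is false. Then there is a sequence of counterexamples $\psi^{(k)}$, with eigenvalues $\mu_k\to0$, along which $N_0\to\infty$ and hence $\varepsilon_k\to0$. We may assume that $s_k\to s$. By (4), the operators $V_k$ converge in norm to $s\,df^0(v)$. By (7), the sums $\sum_n|n|^\kappa\|\psi^{(k)}_n\|^2$ are bounded.

For each fixed $n$ and large $k$,
$$(A-p(n))\psi_n^{(k)}=\varepsilon_k\Big(\big(\mu_k+s_kq(n)\big)\psi^{(k)}_n-(V_k\psi^{(k)})_n\Big), \tag{8}$$
and the right side tends to $0$. Since $A$ has compact resolvent and the tails in $n$ are uniformly small, a subsequence of $\psi^{(k)}$ converges to a unit vector $\psi\in\mathcal N$.

Project (8) onto $\ker(A-p(n))$, which annihilates the left side. Divide by $\varepsilon_k$ and pass to the limit. We obtain $q(n)\psi_n=(\Pi\,df^0(v)\psi)_n$ for all $n$, contradicting nondegeneracy. ∎

### 4.2 Counting small eigenvalues

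The next lemma is the only place where (A1) is used.

**Lemma 8.** *For $0<r\le\gamma$,*
$$\int_I\nu_r(L_M(s))\,ds\le CrM^3,\qquad \frac1{|I|}\int_I\nu_r(L_{\rm out}(s))\,ds\le\frac{CrM}{N_0}.$$

*Proof.* The operator $L^0(s)$ is diagonal, with entries
$$d_{n,j}(s)=\varepsilon^{-1}(\Lambda_j-p(n))-s\,q(n).$$
Let $C_2=1+\sup_s\|V(s)\|$. Call $(n,j)$ *active* if $|d_{n,j}(s)|\le C_2$ for some $s\in I$. Every other entry stays above $C_2$ throughout $I$, or stays below $-C_2$ throughout $I$.

Adding the compression of $V$ moves each ordered eigenvalue by at most $C_2-1$. Thus, for either compression, the number $K$ in Lemma 6 is at most the number of active pairs in the corresponding range of $n$.

An active pair with $|n|\le M$ has $\Lambda_j\le CM^\kappa$. By (A1) there are at most $CM^\kappa$ such $j$. For $L_M$ this gives $K\le CM^3$, and the first bound follows from Lemmas 6 and 7(ii).

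For $L_{\rm out}$, fix $s_0\in I$ and let $\tilde p=p+\varepsilon s_0q$. An active pair satisfies
$$|\Lambda_j-\tilde p(n)|\le C\varepsilon\,(1+|I|M^\kappa).$$
On each of the two intervals making up $\theta M<|n|\le M$, we have $|\tilde p'|\ge cM^{\kappa-1}$. So each $j$ belongs to at most $C(1+\varepsilon M|I|)$ active pairs, and
$$K\le CM^\kappa(1+\varepsilon M|I|).$$
By Lemmas 6 and 7(i),
$$\int_I\nu_r(L_{\rm out}(s))\,ds\le Cr(1+\varepsilon M|I|)=CrM|I|\,(N^{-1}+\varepsilon).$$
Both $N^{-1}$ and $\varepsilon$ are at most $1/N_0$. ∎

### 4.3 Bounds on the inverse

Define $\rho_*$ by $e^{-\rho_*M}=\delta^{18}$. Since $10^4\le b\le N$, we have $M^{-1}\le\rho_*\le N^{-7}$. Divide $I$ into $N^{64}$ closed intervals of length $M^{-8}$, called its *children*.

**Lemma 9.** *The children can be labelled* discarded, ordinary *or* good *so that the following hold for all $k\in P_M\mathcal H$ with $|k|_0<\infty$.*

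*(a) The discarded children have total length at most $|I|/N$. The ordinary children have total length at most $C|I|/N_0$.*

*(b) On ordinary and good children, $L_M(s)$ is invertible and $|L_M(s)^{-1}k|_0\le M^8|k|_0$.*

*(c) On good children, $|L_M(s)^{-1}k|_{\rho_*}\le\delta^{-1/8}|k|_{\rho_*}$.*

*Proof.* Put $R=2C_1\rho_*/\theta$. For large $N_0$ we have $2R\le\gamma$ and $M^{-5}\le\gamma$.

Discard a child if $L_M(s)$ has an eigenvalue in $(-M^{-5},M^{-5})$ at every point of it. Call a remaining child good if it contains a point $s_*$ with
$$\operatorname{dist}\big(0,\operatorname{spec}L_{\rm out}(s_*)\big)\ge M^{-5},\qquad W_{2R}(L_{\rm out}(s_*))\le\theta\rho_*M. \tag{9}$$
Call it ordinary otherwise.

**(a)** By Lemma 8, the discarded children have total length at most $CM^{-2}\le|I|/N$.

By the same lemma, the first condition in (9) fails on a subset of $I$ of relative measure at most $CM^{-4}/N_0$. The mean of $W_{2R}(L_{\rm out}(s))$ over $I$ is at most $CRM/N_0$. Since $R/\rho_*$ is a constant, Markov's inequality shows that the second condition fails on a set of relative measure at most $C/N_0$. The ordinary children lie in the union of these two sets.

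**(b)** We first convert $L^2$ bounds into bounds in $|\cdot|_\rho$. Suppose that $L_Mh=k$ and $\|h\|_\rho\le\Gamma\|k\|_\rho$, with $\Gamma\ge1$ and $0\le\rho\le1/N$. The identity
$$Ah=p(D)h+\varepsilon\big(k+s\,q(D)h-P_MVh\big)$$
and (5) give $\|Ah\|_\rho\le CM^2\Gamma\|k\|_\rho$. By (A2) and Cauchy–Schwarz in $n$,
$$|h|_\rho\le CM^{5/2}\,\Gamma\,|k|_\rho. \tag{10}$$

Across one child, $L_M(s)$ and $L_{\rm out}(s)$ vary in norm by at most $CM^2\cdot M^{-8}\le M^{-5}/2$. So $\|L_M(s)^{-1}\|\le2M^5$ on every child that is not discarded. Now (10) with $\rho=0$ gives (b).

**(c)** Let $s$ lie in a good child, and write $\rho=\rho_*$. By the variation bound just noted and (9), the ordered eigenvalues of $L_{\rm out}$ satisfy $|\mu_i(s)|\ge|\mu_i(s_*)|/2$. Hence $W_R(L_{\rm out}(s))\le\theta\rho M$.

Apply Lemma 5 with $E=e^{\rho|D|}$, $H=\rho M$ and $d=C_1\rho$. This is allowed by (6), because $E$ commutes with $L^0$. We have $2d/R=\theta$ and $4/R\le M$, so
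$$\|L_{\rm out}(s)^{-1}y\|_\rho\le Me^{2\theta\rho M}\|y\|_\rho$$
for all $y$ supported in $\theta M<|n|\le M$.

Let $L_Mh=k$, and split $h=h_{\rm in}+h_{\rm out}$ at $|n|=\theta M$. Then
$$\|h_{\rm in}\|_\rho\le e^{\theta\rho M}\|h\|\le2M^5e^{\theta\rho M}\|k\|_\rho,\qquad h_{\rm out}=L_{\rm out}^{-1}\big(k-P_MVh_{\rm in}\big)_{\rm out}.$$
So we may take $\Gamma=CM^6e^{3\theta\rho M}=CM^6\delta^{-0.09}$ in (10). This gives
$$|h|_\rho\le M^9\delta^{-0.09}|k|_\rho\le\delta^{-1/8}|k|_\rho,$$
because $M^9=N^{81}\le\delta^{-0.01}$. ∎

## 5. One step of the iteration

**Proposition 10.** *On each child $J$ that is not discarded there is a map $h:J\to\mathcal D_M$, with $|h|_0\le\delta^{3/4}$, such that $u_+=u+h$ is*

* *an $(M,2b)$-family if $J$ is good;*
* *an $(M,b/18)$-family if $J$ is ordinary.*

*Proof.* Let $\rho=\rho_*$ if $J$ is good, and $\rho=0$ if $J$ is ordinary. In both cases $L_M(s)^{-1}$ has norm at most $\delta^{-1/8}$ for $|\cdot|_\rho$, by Lemma 9.

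*The old error in the weighted norm.* Let $r=F(s,u(s))$. For $|n|>N$ we have $r_n=g(u)_n$. Split the sum defining $|r|_\rho$ at $|n|=N^7$. Use (4) and $\rho\le N^{-7}$ on the lower part, and (5) on the upper part. Since $\delta\ge N^{-N}$, we get
$$|r|_\rho\le e\,\delta+Ce^{-N^6/2}\le3\delta .$$

*Solving the truncated equation.* Put $Q(h)=g(u+h)-g(u)-Vh$. For $h$ of degree at most $M$, the equation $P_MF(s,u+h)=0$ is equivalent to
$$h=-L_M(s)^{-1}P_M\big(r+Q(h)\big). \tag{11}$$
On the ball $\{h\in P_M\mathcal H:|h|_\rho\le\delta^{3/4}\}$, the right side has norm at most
$$\delta^{-1/8}(3\delta+C\delta^{3/2})<\delta^{3/4}.$$
Its Lipschitz constant is at most $C\delta^{5/8}<1/2$. So there is a unique fixed point $h(s)$ in this ball.

The right side of (11) is a $C^2$ function of $(s,h)$ with values in $\mathcal D_M$. By the uniform contraction principle $h$ is $C^2$ for $|\cdot|_\rho$. Then (11) shows that $h:J\to\mathcal D_M$ is $C^2$.

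*The new error.* Since $L^0h$ has degree at most $M$,
$$F(s,u_+)=(1-P_M)\big(r+g(u+h)-g(u)\big).$$
Therefore
$$|F(s,u_+)|_0\le e^{-\rho M}(3\delta+C\delta^{3/4})\le e^{-\rho M}\delta^{1/2}.$$
On a good child this is at most $\delta^{18}=M^{-2b}$. On an ordinary child it equals $\delta^{1/2}=M^{-b/18}$.

*Derivatives in $s$.* Let $L_+=L^0+P_M\,dg(u_+)$, acting on $\mathcal D_M$. It differs from $L_M$ by an operator of norm $O(\delta^{3/4})$ for $|\cdot|_0$. By Lemma 9(b), $L_+^{-1}$ exists and has norm at most $2M^8$ for $|\cdot|_0$. Differentiating $P_MF(s,u_+)=0$ gives
$$L_+u_+'=q(D)u_+,\qquad L_+u_+''=2q(D)u_+'-P_M\,d^2g(u_+)[u_+',u_+'].$$
Hence $|u_+'|_0\le CM^{10}$ and $|u_+''|_0\le CM^{28}\le M^{30}$. In particular $|h''|_0\le2M^{30}$.

Taylor's formula with step $\tau=\delta^{3/8}\le|J|/2$ now gives
$$|h'|_0\le2\delta^{3/4}/\tau+\tau M^{30}\le3M^{30}\delta^{3/8}.$$
Also $|\partial_th|_0\le M\delta^{3/4}$. Since $\delta\le N^{-10^4}$, we obtain $[\![h]\!]\le\delta^{1/4}\le N^{-1}-M^{-1}$. This gives the last condition in (4) for $u_+$. ∎

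## 6. Proof of Theorem 4

**The first approximation.** Write $P=P_{N_0}$. The operator $A-p(D)$ has a bounded inverse from $(1-\Pi)P\mathcal H$ to $(1-\Pi)\mathcal D_{N_0}$, because only finitely many $n$ are involved. We need no estimate of its norm. Put
$$w_s=-(A-p(D))^{-1}(1-\Pi)Pf^0(v_s),\qquad u^0(s)=Pv_s+\varepsilon w_s .$$
Using $s\,q(D)v_s=\Pi f^0(v_s)$, we find
$$F(s,u^0)=g(u^0)-Pf^0(v_s)-\varepsilon s\,q(D)w_s .$$
As $\varepsilon\to0$ with $N_0$ fixed, this tends to $f^0(Pv_s)-Pf^0(v_s)$ in $|\cdot|_0$, uniformly in $s$. Since $v$ is smooth in $t$, the norm of this limit and $[\![Pv_s-v_s]\!]$ decay faster than any power of $N_0$.

So for each large $N_0$ there is $\varepsilon(N_0)\in(0,1/N_0]$ with the following property. For $\varepsilon\le\varepsilon(N_0)$, the map $u^0$ is an $(N_0,10^4)$-family on each of the $N_0^8$ equal subintervals of $[1,2]$. These intervals form generation $0$.

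**The iteration.** Let $N_k=N_0^{9^k}$. Given an interval of generation $k-1$, apply Proposition 10 to it. Each child that is not discarded has a history of $k$ labels, each ordinary or good. Keep the child in generation $k$ if at most $k/10$ of these labels are ordinary, and *abandon* it otherwise.

An interval of generation $k$ then carries an $(N_k,b)$-family with
$$10^4(4/3)^k\le10^4\,2^{9k/10}\,18^{-k/10}\le b\le10^4\,2^k\le N_k. \tag{12}$$
Hence Proposition 10 applies again, and the construction continues indefinitely.

**Measure.** The children discarded at all steps have total length at most $\sum_kN_k^{-1}\le2/N_0$.

Let $\varpi=C/N_0$ be the bound in Lemma 9(a) on the proportion of ordinary children. Fix $S\subset\{1,\dots,k\}$. Consider the children produced at step $k$ whose history is ordinary at every step in $S$. The bound $\varpi$ holds inside each parent separately, so by induction on the steps these children have total length at most $\varpi^{|S|}$.

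Summing over the sets $S$ with $|S|>k/10$, the intervals abandoned at step $k$ have total length at most $2^k\varpi^{k/10}$. The set of $s\in[1,2]$ belonging to every generation therefore has measure at least
$$1-\frac2{N_0}-\sum_{k\ge1}\big(2\varpi^{1/10}\big)^k\ge1-CN_0^{-1/10}.$$

**Convergence.** Take $s$ in this set, other than the countably many endpoints. It lies in a unique nested sequence of intervals, with approximations $u^k(s)$ and exponents $b_k$. By (12), $b_k\to\infty$. For every $j\ge0$,
$$|\partial_t^j(u^{k+1}-u^k)|_0\le N_k^{\,9j-3b_k/4},$$
which is summable in $k$. So $u^k\to u$ in $C^\infty(\mathbb T;L^\infty)$, and $|u-v_s|_0\le2/N_0$.

Since $F(s,u^k)\to0$ and $A$ is closed, the coefficients of $u$ lie in $D(A)$ and $F(s,u)=0$. The equation then shows that $Au\in C^\infty(\mathbb T;L^\infty)$.

**Conclusion.** We have shown the following for each large $N_0$ and every $\varepsilon\le\varepsilon(N_0)$. For all $\eta$ in a subset of $[\varepsilon,2\varepsilon]$ of relative measure at least $1-CN_0^{-1/10}$, equation (2) has a solution with $|\eta^{-1/(\ell-1)}U_\eta-v|_0\le2/N_0$.

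Apply this with $\varepsilon=2^{-i}$ for large $i$, letting $N_0=N_0(i)\to\infty$ slowly enough that $2^{-i}\le\varepsilon(N_0(i))$. The union of the resulting sets has density one. ∎

## 7. Proofs of Theorems 1–3

It remains to find nondegenerate solutions of (3).

### 7.1 Theorem 1

Put $u(t,x)=U(\omega t,x)$, with $\omega^2=\lambda^2+\sigma\eta$ and $\sigma=\operatorname{sign}\beta$. This is case (W) with $q(n)=\sigma n^2$. By (1), $\mathcal N$ is spanned by $\varphi\cos t$. For $v=\alpha\varphi\cos t$, equation (3) reads
$$\sigma\alpha=c_\ell\,\beta\,\alpha^\ell,\qquad c_\ell=\frac1\pi\int_0^{2\pi}\cos^{\ell+1}t\,dt>0 .$$
It has the simple root $\alpha_0=(c_\ell|\beta|)^{-1/(\ell-1)}$, so Theorem 4 applies. For small $\eta$ the first harmonic of $U_\eta$ is nonzero, so the period is minimal. ∎

### 7.2 Theorem 2 on a general domain

Let $A=-\Delta+m$, $\lambda^2=\Lambda_1+m$, $f=\sigma u^3$ and $q(n)=\sigma n^2$. Since $\Omega$ is connected, $\lambda^2$ is a simple eigenvalue of $A$. Its normalised eigenfunction $\varphi$ does not depend on $m$. For either sign, (3) reads
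$$D^2v=\Pi v^3. \tag{13}$$

Restrict $m$ to a bounded interval. We claim that there is $n_0$, independent of $m$ in this interval, such that (13) has a smooth nondegenerate solution with nonzero first harmonic whenever
$$n^2\lambda^2\notin\operatorname{spec}A\qquad\text{for }n=0,2,3,\dots,n_0. \tag{14}$$

The claim proves the first part of the theorem. Indeed, if (14) fails then $\Lambda+m=n^2(\Lambda_1+m)$ for some Dirichlet eigenvalue $\Lambda$ and some $n\le n_0$ with $n\ne1$. For bounded $m$ only finitely many pairs $(n,\Lambda)$ can occur, and each determines $m$.

To prove the claim, assume (14) and write $v=\alpha\varphi\cos t+w$, where $w\in\mathcal N$ has only harmonics $|n|>n_0$. Let $\mathcal K=D^{-2}(1-P_{n_0})\Pi$. Then (13) becomes
$$\alpha=\frac1\pi\int_0^{2\pi}\!\!\int_\Omega v^3\varphi\cos t\,dx\,dt,\qquad w=\mathcal Kv^3. \tag{15}$$

The first equation involves neither $m$ nor $n_0$. At $w=0$ it has the simple root $\alpha_0$ of §7.1. By the implicit function theorem it has a Lipschitz solution $\alpha(w)$, with $\alpha(0)=\alpha_0$, on a fixed small ball $|w|_1\le r_0$.

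By (A2), the projection onto $\ker(A-n^2\lambda^2)$ has norm at most $C|n|^{2\zeta}$ on $L^\infty$, uniformly for bounded $m$. So $\mathcal K$ has norm at most $Cn_0^{2\zeta-2}$ for $|\cdot|_1$. For large $n_0$, the second equation in (15), with $\alpha=\alpha(w)$, is therefore a contraction of this ball. Its solution satisfies $|w|_1\le Cn_0^{2\zeta-2}$. In particular $v$ is analytic in $t$, and $\alpha$ is close to $\alpha_0$.

Finally, let $\psi=a\,\varphi\cos t+\tilde\psi$ solve the linearised equation, with $\tilde\psi$ supported in $|n|>n_0$. Since the root $\alpha_0$ is simple and $w$ is small, the linearisation of the first equation in (15) gives $|a|\le C\|\tilde\psi\|$. That of the second gives $\|\tilde\psi\|\le Cn_0^{-2}(|a|+\|\tilde\psi\|)$. So $\psi=0$ if $n_0$ is large. ∎

### 7.3 Theorem 2 on the square

Take $\Omega=(0,\pi)^2$, $m=0$ and $\lambda^2=2$, and restrict $\mathcal H$ to odd harmonics. Then $\mathcal N$ has the orthogonal basis
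$$\cos nt\,\sin jx\,\sin ky,\qquad n,j,k\ge1,\quad n\text{ odd},\quad j^2+k^2=2n^2 .$$
Let $\xi$ and $\xi_3$ be the basis elements with indices $(1,1,1)$ and $(3,3,3)$. Every basis element other than $\xi$ has $n\ge3$.

Let $\|\cdot\|_*$ be the $\ell^1$ norm of Fourier coefficients on $\mathbb T^3$. It is submultiplicative and dominates the sup norm. On $\mathcal N$ it equals the $\ell^1$ norm of the coefficients in the above basis. The triple-angle formulas give
$$\Pi\xi^3=\tfrac{27}{64}\,\xi+\tfrac1{64}\,\xi_3 .$$

For $w\in\mathcal N$ with $w\perp\xi$ and $\|w\|_*\le r:=1/30$, write $\Pi(\xi+w)^3=c(w)\,\xi+Y(w)$ with $Y(w)\perp\xi$. The $\xi$-coefficient of $\xi^2w$ is $\langle\xi^3,w\rangle/\langle\xi,\xi\rangle$, which has modulus at most $r/64$. Hence
$$c(w)\ge\tfrac{27}{64}-\tfrac{3r}{64}-3r^2-r^3>0.416,\qquad\|Y(w)\|_*\le\tfrac1{64}+(1+r)^3-1<0.12 .$$

Since $0.12/(9\cdot0.416)<1/30$, the continuous map $w\mapsto D^{-2}Y(w)/c(w)$ sends this ball into itself. It is compact, because each $n$ carries only finitely many basis elements. By Schauder's theorem it has a fixed point $w$.

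Then $v=c(w)^{-1/2}(\xi+w)$ solves (13), and
$$\|v\|_\infty^2\le(31/30)^2/0.416<3 .$$
The inequality $\|D^{k+2}v\|_*\le\|D^k(v^3)\|_*$ shows by induction that $v$ is smooth in $t$.

Consider the quadratic form
$$\mathcal B(\psi)=\iint\big(\psi_t^2-3v^2\psi^2\big),\qquad\psi\in\mathcal N,\ \psi_t\in L^2 .$$
It is positive definite on $\xi^\perp$, since $n^2\ge9>3\|v\|_\infty^2$ there. By (13), $\mathcal B(v)=-2\iint v^4<0$.

A nonzero solution $\psi$ of the linearised equation would lie in the kernel of $\mathcal B$. Then $\mathcal B\le0$ on the two-dimensional span of $v$ and $\psi$. This span meets $\xi^\perp$ nontrivially, a contradiction. So $v$ is nondegenerate, and Theorem 4 applies. ∎

### 7.4 Theorem 3

Let $p$ and $q$ be the affine functions with
$$(p(0),p(1))=(\Lambda_a,\Lambda_b),\qquad(q(0),q(1))=\pm\mathsf T(\alpha_1^2,\alpha_2^2).$$
Since $\mathsf T$ is invertible, the vector $(q(0),q(1))$ is parallel to $(1,1)$ for at most one value of $\alpha_1/\alpha_2$. It is parallel to $(\Lambda_a,\Lambda_b)$ for at most one more. Exclude these two values. Then $q_1\ne0$, and $\omega_1,\omega_2$ are rationally independent for all but countably many $\eta$.

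The substitution $u=e^{i\omega_1t}\,U((\omega_2-\omega_1)t,x)$ gives (2) in case (S), with $f=\pm|U|^2U$. By the hypothesis on the spectrum,
$$\mathcal N=\{y_1\varphi_a+y_2\varphi_be^{it}:y\in\mathbb R^2\}.$$
Equation (3) reads
$$q(k-1)\,y_k=\pm\,y_k\big(\mathsf T(y_1^2,y_2^2)\big)_k,\qquad k=1,2 .$$
It is solved by $y=(\alpha_1,\alpha_2)$. Up to sign, its Jacobian there is $2\operatorname{diag}(\alpha)\,\mathsf T\operatorname{diag}(\alpha)$, which is invertible. Theorem 4 applies. ∎
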